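\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\CC{\mathbb{C}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\newcommand{\dkr}{\mathrm{d_{KR}}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{claim}[proposition]{Claim}
\newtheorem{rmk}[proposition]{Remark}

\begin{document}
\title[Beyond logarithmic continuity]{Continuity of the integrated density of states in the disorder: beyond every power of the logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hislop--Marx and Shamis showed that the integrated density of states of the Anderson model on $\Z^d$ depends on the single-site distribution with a logarithmic modulus of continuity. We prove that for $d\ge2$, at every distribution with a finite first moment, the modulus is smaller than any negative power of the logarithm. This follows from the same improvement of the Craig--Simon bound, valid at all energies and for all such distributions, including Bernoulli ones. We also show that no power larger than $d$ can hold uniformly in the distribution.
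\end{abstract}

\maketitle

\section{Introduction}

Hislop and Marx \cite{hm} and Shamis \cite{sh} estimated how much the integrated density of states (IDS) of the Anderson model can change when the law of the potential is perturbed. The model is the operator
\[
(H\psi)(x)=\sum_{y\sim x}(\psi(x)-\psi(y))+V(x)\psi(x)
\]
on $\ell^2(\Z^d)$, where the $V(x)$ are independent with law $\mu$. Writing $H_\Lambda$ for its compression to a cube $\Lambda$, the IDS is
\[
N(E)=\lim_{\Lambda\nearrow\Z^d}|\Lambda|^{-1}\,\E\operatorname{tr}\mathbf 1_{(-\infty,E]}(H_\Lambda).
\]
We write $\rho=dN$, and use $\tilde N,\tilde\rho$ for a second law $\tilde\mu$. Laws are compared in the Kantorovich--Rubinstein metric
\[
\dkr(\mu,\tilde\mu)=\min\{\E|X-\tilde X|:\ X\sim\mu,\ \tilde X\sim\tilde\mu\}.
\]
For bounded potentials, the main result of \cite{sh} reads as follows.

\begin{theorem*}[Shamis]
Let $\mu,\tilde\mu$ be supported in a fixed bounded interval, and let $\delta=\dkr(\mu,\tilde\mu)<1$. Then $\dkr(\rho,\tilde\rho)\le\delta$, and
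\begin{equation}\label{eq:sh}
\sup_E|N(E)-\tilde N(E)|\le\frac{C}{\log(1/\delta)}.
\end{equation}
\end{theorem*}

The first inequality is sharp; see \cite{hm3} for another proof and extensions. The logarithm in \eqref{eq:sh}, already present in \cite{hm}, comes from the bound $\rho([E-\epsilon,E+\epsilon])\le C/\log(1/\epsilon)$ of Craig and Simon \cite{cs}, which cannot be improved for general ergodic potentials \cite{gk}.

For independent potentials, better bounds are known if $\mu$ is regular \cite{chk}, or if $d=1$, where $N$ is H\"older continuous by a theorem of Le Page (see \cite{ckm}). Imbrie \cite{im} obtained any prescribed power of the logarithm for a discrete law with sufficiently many atoms, at sufficiently large disorder. Near the bottom of the spectrum, Wegner estimates for Bernoulli potentials are part of the proofs of localization in \cite{ds,lz,llz}. To our knowledge, no improvement of \cite{cs} at all energies was known for Bernoulli potentials in any dimension $d\ge2$.

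For $0<\delta\le e^{-20}$ put
\[
\Omega(\delta)=\exp\left(-c_d\,\frac{(\log\log(1/\delta))^2}{\log\log\log(1/\delta)}\right),
\]
where $c_d>0$ is a small constant depending only on $d$.

\begin{theorem}\label{th:law}
Let $d\ge2$ and $\int|v|\,d\mu(v)<\infty$. There is $C_\mu$ such that every $\tilde\mu$ with $\dkr(\mu,\tilde\mu)\le\delta\le e^{-20}$ satisfies
\[
\sup_E|N(E)-\tilde N(E)|\le C_\mu\,\Omega(\delta).
\]
In particular, the left-hand side is at most $C_{\mu,p}(\log(1/\delta))^{-p}$ for every $p>0$.
\end{theorem}

We deduce this from a bound in the energy.

\begin{theorem}\label{th:energy}
Let $d\ge2$ and $\int|v|\,d\mu(v)<\infty$. Then, for $0<\epsilon\le e^{-20}$,
\[
\sup_E\rho([E-\epsilon,E+\epsilon])\le C_\mu\,\Omega(\epsilon).
\]
\end{theorem}

\begin{rmk}
Unless $\mu$ is a point mass, there is $\lambda\in(0,1)$ with
\begin{equation}\label{eq:spread}
\sup_{t\in\R}\mu([t-\lambda,t+\lambda])\le1-\lambda .
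\end{equation}
The constant $C_\mu$ depends only on $d$, $\lambda$ and a bound on the first moment.
\end{rmk}

The dependence on $\lambda$ cannot be removed.

\begin{proposition}\label{pr:lower}
For $d\ge1$ and small $\delta>0$ there are two-point laws $\mu,\tilde\mu$ on $[-2d-1,1]$ with $\dkr(\mu,\tilde\mu)=\delta$ and $\sup_E|N(E)-\tilde N(E)|\ge c(d)(\log(1/\delta))^{-d}$.
\end{proposition}

\begin{rmk}
Thus \eqref{eq:sh} is the best uniform estimate for $d=1$. For $d\ge2$ the best uniform power lies between $1$ and $d$, and we do not determine it. For fixed compactly supported $\mu$ it is natural to expect H\"older continuity, as in dimension one. Our method does not reach it.
\end{rmk}

The proof has three parts. First, a column of the Green function is very unlikely to have a steep cliff, and it is abnormally small at only few sites. Second, the symmetry of the Green function turns two simultaneous resonances into such an abnormally small value. Hence a resonance in a block is unlikely, whatever the potential outside the block. Third, a compactly supported approximate eigenfunction forces a sequence of resonances, one for each level of its decay, and their probabilities multiply.

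Two devices in the first part appear in the probabilistic unique continuation principle of Li, Liu and Zhang \cite{llz}: choosing a Cauchy surface with few large values, and taking a union bound over short records of small values while revealing the potential along diagonals. Diagonal propagation was used earlier in \cite{ds}, and a related result on supports of eigenfunctions is in \cite{full}. Gaining one factor of probability per scale of decay is also the strategy of \cite{im}.

\section{Preliminaries}

Constants $C,c>0$ may depend on $d$, $\lambda$ and the first moment. We write $Q_j=[-j,j]^d\cap\Z^d$, $O_j(x)=\{y\in\Z^d:|y-x|_1\le j\}$, $O_j=O_j(0)$ and $\Sigma_j=O_j\setminus O_{j-1}$.

\subsection{Rank inequalities}
A perturbation of rank $k$ changes an eigenvalue counting function by at most $k$. This has two standard consequences. For any coupling $(X,\tilde X)$ of $\mu,\tilde\mu$ and any $\epsilon\ge0$,
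\begin{equation}\label{eq:rank}
\tilde N(E)\le N(E+\epsilon)+\PP(|X-\tilde X|>\epsilon).
\end{equation}
For an interval $I$ and a cube $\Lambda$ of side $L$,
\begin{equation}\label{eq:box}
\rho(I)\le|\Lambda|^{-1}\,\E\operatorname{tr}\mathbf 1_I(H_\Lambda)+C/L.
\end{equation}

\subsection{Anti-concentration and linear algebra}
Let $v_1,\dots,v_\nu$ be independent, with a law satisfying \eqref{eq:spread}. If at least $p\ge1$ of the real numbers $a_i$ have modulus at least $a>0$, the Kolmogorov--Rogozin inequality \cite{ro} gives
\begin{equation}\label{eq:kr}
\sup_t\PP\Big(\Big|\sum a_iv_i-t\Big|\le\lambda a\Big)\le C/\sqrt p .
\end{equation}
The next lemma is a stable form of an observation of Odlyzko \cite{od}.

\begin{lemma}\label{l:od}
The vector $(v_i)$ lies within $\ell^\infty$-distance $\lambda/(\nu+1)$ of a given $k$-dimensional subspace of $\CC^\nu$ with probability at most $(1-\lambda)^{\nu-k}$.
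\end{lemma}

\begin{proof}
Choose $k$ coordinates for which the minor of a basis matrix has maximal modulus. By Cramer's rule, on the subspace every other coordinate is a combination of these with coefficients of modulus at most $1$. Given these $k$ variables, each of the others must therefore lie in a fixed interval of radius $\lambda$.
\end{proof}

\begin{lemma}\label{l:width}
Suppose a bounded absolutely convex set $\mathcal K\subset\CC^\nu$ does not lie within Euclidean distance $\eta$ of any $k$-dimensional subspace. Then it contains the ball of radius $\eta/(2\nu)$ in some $(k+1)$-dimensional subspace.
\end{lemma}

\begin{proof}
Take $\psi_0,\dots,\psi_k\in\mathcal K$ spanning at least half the supremal volume. Each is at distance at least $\eta/2$ from the span of the others, since otherwise replacing it would more than double the volume. So $\psi=\sum c_i\psi_i$ satisfies $\sum|c_i|\le2\nu\|\psi\|/\eta$.
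\end{proof}

\subsection{Scales and Green functions}\label{s:scales}
Let $n$ be sufficiently large in terms of the constants, and set
\[
r=\lfloor n^{1/(1000d)}\rfloor,\qquad \ell=r^{100d}\le n^{1/10},\qquad A=e^{\log^2n}.
\]
In Sections \ref{s:cliff}--\ref{s:res} we assume that $d\ge2$, that $\mu$ is supported in $[-A,A]$ and satisfies \eqref{eq:spread}, and that $|E|\le2A$. A probability \emph{over a set $X$} means that $V$ is random on $X$ and takes arbitrary fixed values in $[-A,A]$ elsewhere. All bounds are uniform in these values.

For an arbitrary deterministic $\kappa:\Z^d\to[e^{-n},1]$ let
\[
T=H-E-i\kappa,\qquad G=T^{-1}.
\]
Then $\|G\|\le e^n$, $G(x,y)=G(y,x)$, and
\begin{equation}\label{eq:ward}
\im G(x,x)=\sum_y\kappa(y)|G(x,y)|^2>0.
\end{equation}
Applying the Cauchy--Schwarz inequality to $\psi=GT\psi$ gives
\begin{equation}\label{eq:test}
|\psi(x)|^2\le|G(x,x)|\,\|\kappa^{-1/2}T\psi\|^2,\qquad\psi\in\ell^2(\Z^d).
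\end{equation}

The equation $(Tw)(x)=0$ expresses $w(x+e_1)$ through the other values of $w$ on $O_1(x)$, with coefficients of total modulus at most $4A$. We call the iteration of this rule \emph{propagation}. Starting from two adjacent hyperplanes orthogonal to $e_1$, it computes $w(x+e_1)$ using only equations in the cone $\{y:\sum_{k\ge2}|y_k-x_k|\le x_1-y_1\}$. In $s$ steps it multiplies the supremum norm by at most $(4A)^s$. Note that $(4A)^{Cr}\le e^{r^2}$ and $(4A)^{C\ell}\le e^{\ell^2}$.

\section{Proof of Theorem~\ref{th:law} and Theorem~\ref{th:energy}}

\subsection{Absence of cliffs}\label{s:cliff}
The local size of a function $w$ is measured by
\[
h_w(x)=\log\max\Big(e^{-n},\ \max_{O_r(x)}|w|\Big).
\]

\begin{proposition}\label{pr:cliff}
Fix $x$ and a set $F$ of at most two sites outside $O_{3r}(x)$. With probability at least $1-e^{-r^{1/3}}$ over $O_{3r}(x)$, every $w=Gf$ with $\operatorname{supp}f\subset F$ and $\|f\|_\infty\le1$ satisfies $h_w(x')\le h_w(x)+r^4$ for all $x'\sim x$.
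\end{proposition}

\begin{proof}
Let $x=0$, and suppose that some $w$ violates the conclusion. We show that $w$ is large on a set $Y$ where it is described by far fewer than $|Y|$ parameters, and then that this is unlikely.

\smallskip\noindent\emph{Step 1: the set $Y$.}
The numbers $a_j=\log\max_{O_j}|w|-h_w(0)$ are nondecreasing, with $a_{r+1}>r^4$ and $a_j\le2n+1$. Let $p=2d+1$. There is $j\in(r,r+C\log n]$ with $a_{j+p}-a_j\le3^{-p-1}a_j$, since otherwise $a_j$ would grow geometrically past $2n+1$. Put $m=\lfloor3^{-p}a_j\rfloor\ge r^3$, and rescale $w$ so that
\[
\max_{O_{j+p}}|w|=1,\qquad\text{whence}\qquad\max_{O_j}|w|>e^{-m},\quad\max_{O_r}|w|\le e^{-3^pm}.
\]
For $0\le t\le p$ let $K_t$ count the sites of $O_{j+t}$ where $|w|>e^{-3^tm}$. Since $K_0\ge1$ and $K_p\le Cr^d$, some $t<p$ has $K_{t+1}\le\sqrt r\,K_t$. Put $\theta=e^{-3^tm}$. Then $\log(1/\theta)$ is an integer in $[r^3,3n]$.

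The sites counted by $K_t$ lie outside $O_r$. After applying a lattice symmetry and multiplying $w$ by a power of $i$, we find $s\in(r,j+t]$ such that at least $cK_t/\log n$ sites $y\in\Sigma_s$ have $y_1>r/d$ and $\re w(y)\ge\theta/2$. For an integer $1\le a\le r/d$ set
\[
\mathcal C=\{y\in O_{s+1}:y_1\ge a-1\},\qquad\Pi=\{y\in\mathcal C:y_1\le a\},
\]
\[
S=\{y\in\Pi:|w(y)|>\theta^3\}.
\]
By averaging, choose $a$ with $|S|\le CK_{t+1}/r$.

Propagation from $\Pi$ determines $w$ on $\mathcal C$. On $\mathcal C\cap O_s$ it uses only equations in $O_{s-1}$. Let $\hat w$ be the function on $\mathcal C\cap O_s$ propagated from the data $w\mathbf 1_S$. Then $|w-\hat w|\le e^{r^2}\theta^3\le\theta^2$ there. The set
\[
Y=\{y\in\Sigma_s:\ y_1>a,\ \re\hat w(y)\ge\theta/3\}
\]
has at least $cK_t/\log n$ elements. In particular $\hat w\ne0$, and
\begin{equation}\label{eq:YS}
S\neq\emptyset,\qquad\nu:=|Y|\ge r^{0.4}|S|.
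\end{equation}

\smallskip\noindent\emph{Step 2: counting the possibilities.}
Fix the symmetry, $\theta,s,a,S$, and the potential on $O_{s-1}$. Then $\hat w$ is a fixed linear function of $w|_S\in\R^{2|S|}$. Let $\varepsilon=A^{-2}$. Let $\Gamma$ consist of $\theta/3$ and the numbers $\pm\varepsilon\theta(1+\varepsilon)^k$, $k\ge0$, that lie in $[-3,3]$. Record the signs of
\[
\re\hat w(y)-g,\quad\im\hat w(y)-g\qquad(y\in\mathcal C\cap\Sigma_s,\ g\in\Gamma).
\]
These are at most $A^4$ affine functions. Since $K$ affine functions on $\R^D$ have at most $(2K+1)^D$ sign patterns, there are at most $A^{9|S|}$ patterns. The pattern determines $Y$, and numbers $b_y$ such that
\begin{equation}\label{eq:by}
|b_y|\ge\theta/3,\qquad|w(y)/b_y-1|\le CA^{-2}\qquad(y\in Y).
\end{equation}
Including the symmetry and $\theta,s,a,S$, there are at most $A^{10k}$ choices with $|S|=k$. We show that each choice obeying \eqref{eq:YS} is realized with conditional probability at most $2e^{-c\nu}$. This suffices, because $\sum_{k\ge1}2A^{10k}e^{-cr^{0.4}k}\le e^{-r^{1/3}}$.

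\smallskip\noindent\emph{Step 3: the potential on $Y'=Y+e_1\subset\Sigma_{s+1}$.}
Fix $V$ outside $Y\cup Y'$. Let $T_v$ be the operator $T$ with potential $v$ on $Y'$ and $0$ on $Y$. Let $\mathcal K_v$ be the absolutely convex set of $\psi\in\ell^2(\Z^d)$ such that
\[
T_v\psi=0\text{ off }Y\cup F,\qquad|\psi|\le1\text{ on }O_{s+1},\qquad|\psi|\le\theta^3\text{ on }\Pi\setminus S.
\]
Then $w\in\mathcal K_v$ for $v=V|_{Y'}$. Call $v$ \emph{wide} if the set of restrictions $\mathcal K_v|_{Y'}$ does not lie within distance $\theta^{1.2}$ of a subspace of dimension $k_0=\lfloor(1-\lambda/8)\nu\rfloor$.

For wide $v$, apply Lemma~\ref{l:width} and lift an orthonormal basis of the resulting subspace. This gives a linear extension operator on a $(k_0+1)$-dimensional subspace of $\CC^{Y'}$, which maps unit vectors into $\theta^{-1.3}\mathcal K_v$. The vectors whose extensions vanish on $S\cup F$ form a subspace $\mathcal W_v$ of codimension at most $\lambda\nu/8+|S|+2\le\lambda\nu/6$ in $\CC^{Y'}$.

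The extension $\psi$ of a unit vector of $\mathcal W_v$ has modulus at most $\theta^{1.7}$ on $\Pi$, and hence at most $\theta^{1.6}$ on $Y$ by propagation. Also $|T_v\psi|\le4A\theta^{-1.3}$ on $Y$. If $\psi'$ is obtained in the same way from another wide $v'$, the symmetry of the operators gives
\[
\Big|\sum_{Y'}(v-v')\psi\psi'\Big|=\Big|\sum_Y(\psi'\,T_v\psi-\psi\,T_{v'}\psi')\Big|\le8A\nu\theta^{0.3}<\lambda.
\]
Thus the diagonal matrix $v-v'$ is within norm $\lambda$ of a matrix of rank at most $\lambda\nu/3$. So at most $\lambda\nu/3$ of its entries exceed $\lambda$ in modulus. For independent samples $v,v'$, each entry does so with probability at least $\lambda$, independently of the others. By Hoeffding's inequality $\PP(v\text{ is wide})^2\le e^{-2c\nu}$.

\smallskip\noindent\emph{Step 4: the potential on $Y$.}
Fix $v$ that is not wide. Propagate through $\mathcal C$, but at $y\in Y$ use the value $w(y+e_1)$ instead of the equation. This expresses $w|_{\mathcal C}$ linearly through $w|_\Pi$ and $w|_{Y'}$. The map has $\ell^\infty$-norm at most $e^{r^2}$ and does not depend on $V|_Y$.

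On $Y$ we have $Vw=-T_vw$, and all neighbours of $Y$ lie in $\mathcal C$. Hence $(V(y)w(y))_{y\in Y}$ is within $\ell^\infty$-distance $\theta^{1.1}$ of a subspace that is independent of $V|_Y$ and has dimension at most $k_0+|S|\le(1-\lambda/10)\nu$. Divide the coordinates by $b_y$. By \eqref{eq:by}, $V|_Y$ is within $3\theta^{0.1}+C/A\le\lambda/(\nu+1)$ of a fixed subspace of the same dimension. By Lemma~\ref{l:od} this has probability at most $e^{-c\nu}$.
\end{proof}

\subsection{Small values are rare}\label{s:small}
We next pass from maxima on balls to individual sites. The marks in the proof play the role of the records of \cite{llz}.

\begin{proposition}\label{pr:small}
Let $\theta=e^{-\ell^2}$. With probability at least $1-e^{-\ell}$ over $Q_{5\ell}$ the following holds. If $Tw=0$ and $|w|\le1$ on $Q_{5\ell}$, and $\max_{O_r(y)}|w|\ge\theta$ for all $y\in Q_\ell$, then $|w|\ge\theta^{r+1}$ on all but a fraction $\ell^{-1/7}$ of $Q_\ell$.
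\end{proposition}

\begin{proof}
For a lattice unit vector $e$ and $\alpha\in\{\theta,\theta^2,\dots,\theta^r\}$, call $x\in Q_{\ell+r}$ a \emph{drop} if $|w(x)|\ge\alpha$ and $|w(x+e)|<\alpha\theta$. If $|w(y)|<\theta^{r+1}$, then a shortest path to $y$ from the maximum point of $|w|$ in $O_r(y)$ contains a drop for some $e,\alpha$. Since $r^{d+1}\le\ell^{0.015}$, it suffices to show that for each $e,\alpha$ there are at most $C\ell^{d-1/6}$ drops. Assume $e=e_1$, and fix $V$ outside $Q_{\ell+r}$.

Let $\xi\in\CC^D$, $D\le C\ell^{d-1}$, list the values of $w$ at the sites of $Q_{5\ell}$ with $x_1\in\{-2\ell-1,-2\ell\}$. Propagation gives linear functionals $\phi_x$ of norm at most $1/\theta$, independent of $w$, with $w(x)=\phi_x(\xi)$ on $Q_{\ell+r+1}$.

Partition $Q_{\ell+r}$ into at most $C\ell^d/s$ segments in the direction $e_1-e_2$, each with at most $s=\lceil\ell^{1/3}\rceil$ sites. Order them by increasing $x_1+x_2$, and on each line by increasing $x_1$. Consider a segment with sites $x^{j+1}=x^j+e_1-e_2$. Since $x^{j+1}+e_2=x^j+e_1$, the equation gives
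\begin{equation}\label{eq:walk}
\phi_{x^j+e_1}=\sum_{k\le j}(-1)^{j-k}V(x^k)\phi_{x^k}+\chi_j .
\end{equation}
By the shape of the propagation cone, the functionals $\phi_{x^k}$ and $\chi_j$ are determined by the potential on earlier segments.

For a positive definite Hermitian form $q$ let $\|\phi\|_q=\sup\{|\phi(\zeta)|:q(\zeta)\le1\}$. Start from $q=|\cdot|^2$ and go through the segments. If a segment contains a drop $x$ with $\|\phi_{x+e_1}\|_q>\alpha\theta^{1/2}$, mark one such drop and add $|\phi_{x+e_1}|^2/(\alpha\theta)^2$ to $q$. This multiplies $\det q$ by at least $1/\theta$, while $q\le\theta^{-2r-5}|\cdot|^2$ throughout. So there are at most $U=(2r+5)D$ marks, and $q(\xi)\le D+U\le\theta^{-1/4}$. Every drop in an unmarked segment therefore satisfies
\begin{equation}\label{eq:susp}
\|\phi_x\|_q\ge\alpha\theta^{1/8},\qquad\|\phi_{x+e_1}\|_q\le\alpha\theta^{1/2},
\end{equation}
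where $q$ is the form at the start of its segment.

Now fix the set of marks in advance; there are at most $(C\ell^d)^U\le\exp(\ell^{d-0.9})$ choices. Then \eqref{eq:susp} no longer refers to $w$, and $q$ is determined by the earlier segments. Given these, choose $\zeta$ with $q(\zeta)=1$ and $|\re\phi_x(\zeta)|\ge\ell^{-d}\|\phi_x\|_q$ for all $x$ in the current segment. A uniformly random $q$-unit vector has this property with positive probability.

Evaluate \eqref{eq:walk} at $\zeta$, take real parts and apply \eqref{eq:kr}. The $p$-th site of the segment that satisfies the first inequality in \eqref{eq:susp} satisfies the second with conditional probability at most $C/\sqrt p$. So the conditional mean of the number of sites in the segment obeying \eqref{eq:susp} is at most $C\sqrt s$. By Azuma's inequality, their total number exceeds $C\ell^d/\sqrt s$ with probability at most $\exp(-c\ell^d/s^2)$.

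A union bound over the marks, $e$ and $\alpha$ leaves a failure probability below $e^{-\ell}$. On the complementary event the number of drops is at most $sU+C\ell^d/\sqrt s\le C\ell^{d-1/6}$.
\end{proof}

\subsection{Resonances are unlikely}\label{s:res}
Put $\beta=e^{-\ell^3}$, $Q=Q_\ell$ and $Q'=Q_\ell+20\ell e_1$. In this subsection probabilities are over $Q_{30\ell}$.

\begin{claim}\label{cl:full}
With probability at least $1-1/\ell$ the following holds, as does the same statement with $Q,Q'$ interchanged. Let $F\subset Q$ consist of one site, or of two sites at $\ell^\infty$-distance more than $10r$. For every $w=Gf$ with $\operatorname{supp}f\subset F$,
\[
|w(y)|\ge\beta\max_F\max(|f|,|w|)
\]
for all but a fraction $\ell^{-1/7}$ of the sites $y\in Q'$.
\end{claim}

\begin{proof}
Assume the conclusion of Proposition~\ref{pr:cliff} for all such $F$ and all admissible $x\in Q_{29\ell}$, and that of Proposition~\ref{pr:small} for $Q$ and $Q'$. Normalize $\|f\|_\infty=1$.

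Let $\mathcal D$ be the set of sites of $Q_{29\ell}$ at $\ell^\infty$-distance more than $3r$ from $F$. As $d\ge2$, it is connected, with graph diameter at most $C\ell$. So on $\mathcal D$ the function $h_w$ stays within $Cr^4\ell\le\ell^2$ of its maximum $h^*$. Propagating towards $x\in F$ from distance $4r$, in both directions $\pm e_1$, bounds $w$ on $O_1(x)$ and gives $\max(|f(x)|,|w(x)|)\le e^{r^2+h^*}$. In particular $h^*\ge-r^2$, so $h_w>-n$ on $\mathcal D$. Proposition~\ref{pr:small} now applies to $e^{-h^*}w$ around $Q'$. The claim follows since $(r+1)\ell^2+r^2\le\ell^3$.
\end{proof}

\begin{proposition}\label{pr:res}
$\displaystyle\sigma:=\frac1{|Q|}\sum_{x\in Q}\PP\big(|G(x,x)|\ge\beta^{-3}\big)\le C\ell^{-1/14}$.
\end{proposition}

\begin{proof}
Let $V'$ be an independent copy of $V$, and $t_x=V'(x)-V(x)$. Let $V^x$ be $V$ with its value at $x$ replaced by $V'(x)$, and $G^x$ the corresponding Green function. For $t_x\ne0$ put $g_x=G(x,x)+1/t_x$, which is nonzero by \eqref{eq:ward}. The resolvent identity reads
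\begin{equation}\label{eq:one}
G^y(a,b)=G(a,b)-G(a,y)G(y,b)/g_y .
\end{equation}
In particular $G^x(x,x)=1/t_x-1/(t_x^2g_x)$. Hence $|g_x|\le C\beta^3$ on the set
\[
R=\{x\in Q:\ |t_x|>\lambda,\ |G^x(x,x)|\ge\beta^{-3}\}.
\]
Since $V(x)$ is independent of $V^x$, \eqref{eq:spread} gives $\E|R|\ge\lambda\sigma|Q|$. Choose $x,x'\in Q$ and $y\in Q'$ uniformly and independently. The set $R$ does not depend on $V'(y)$, so Jensen's inequality yields
\begin{equation}\label{eq:jensen}
\PP(x,x'\in R,\ |t_y|>\lambda)\ge\lambda^3\sigma^2 .
\end{equation}
By Claim~\ref{cl:full} with $F=\{y\}$, outside an event of probability $C\ell^{-1/7}$ we have
\begin{equation}\label{eq:typ}
|x-x'|_\infty>10r,\qquad|G(x,y)|,\,|G(x',y)|\ge\beta\max(1,|G(y,y)|).
\end{equation}

Suppose that \eqref{eq:typ} and the event in \eqref{eq:jensen} both hold. Choose $\gamma$ with $\gamma^2=-1/g_y$, and put $p_a=\gamma G(a,y)$ for $a\in\{x,x'\}$. By \eqref{eq:one} and the symmetry of $G$,
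\[
G^y(a,a)+1/t_a=p_a^2+g_a,\qquad G^y(y,a)=-\gamma p_a/t_y .
\]
Choose the square root $s_a$ of $G^y(a,a)+1/t_a$ so that $|s_a+p_a|\ge|p_a|$. Then $|s_a-p_a|\le|g_a|/|p_a|$, so
\[
|\gamma|\,|s_a-p_a|\le|g_a|/|G(a,y)|\le C\beta^2 .
\]
Also $|p_a|^2\ge c\beta^2\ge2|g_a|$ by \eqref{eq:typ}, whence $|s_a|\ge|p_a|/2$. The function $w=G^y(s_{x'}\delta_x-s_x\delta_{x'})$ therefore satisfies
\begin{equation}\label{eq:zero}
|w(y)|=\Big|\frac\gamma{t_y}\Big|\,\big|(s_{x'}-p_{x'})p_x-(s_x-p_x)p_{x'}\big|<\beta\max(|s_x|,|s_{x'}|).
\end{equation}

Up to sign, $w$ is one of two functions determined by $(V^y,x,x',V'(x),V'(x'))$. The conditional law of this tuple given $y$ is that of $(V,x,x',V'(x),V'(x'))$. So the tuple is independent of $y$, and by Claim~\ref{cl:full} the probability that one of the two functions obeys \eqref{eq:zero} is at most $1/\ell+2\ell^{-1/7}$. Thus $\lambda^3\sigma^2\le C\ell^{-1/7}$.
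\end{proof}

\subsection{Proof of Theorem~\ref{th:energy}}
If $\mu$ is a point mass, $N$ is a translate of the free IDS, which is H\"older continuous. Otherwise \eqref{eq:spread} holds. Let $\epsilon=e^{-n}$, where we may assume $n$ large, and let $I=[E-\epsilon,E+\epsilon]$. Put
\[
b=\lfloor\ell^{1/40}\rfloor,\qquad M=\Big\lfloor\frac{\log n}{4\log\log n}\Big\rfloor,\qquad k=(d+2)M,\qquad L=b^M .
\]
Then $(2k+2)^M\le n^{1/4}$, $L\le A$, and $1/L\le\Omega(\epsilon)$ if $c_d$ is small. We prove that $\rho(I)\le C/L$.

Truncating the potential at $\pm A$ changes $N$ by at most $C/A$, by \eqref{eq:rank}. It also preserves \eqref{eq:spread} with $\lambda/2$ in place of $\lambda$. After truncation, $\rho(I)=0$ for $|E|>2A$. So we may work in the setting of Section~\ref{s:scales}.

\smallskip\noindent\emph{Step 1: reduction to a deep resonance.}
Let $\Lambda$ be a cube of side $\lfloor L/2\rfloor$. Take $\kappa=e^{-n}$ on $\Lambda$ and $\kappa=1$ elsewhere. We count dimensions as in \cite{des,bk}. Suppose $H_\Lambda$ has more eigenvalues in $I$ than $\Lambda$ has inner boundary sites. Then some unit vector $\psi$ in the corresponding spectral subspace vanishes on the inner boundary. Extended by zero, it satisfies $\|\kappa^{-1/2}T\psi\|\le2e^{-n/2}$. By \eqref{eq:test}, some $z\in\Lambda$ has $|G(z,z)|\ge e^n/(4|\Lambda|)\ge e^{0.9n}$. So \eqref{eq:box} gives
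\begin{equation}\label{eq:red}
\rho(I)\le C/L+\sum_{z\in\Lambda}\PP\big(|G(z,z)|\ge e^{0.9n}\big).
\end{equation}

\smallskip\noindent\emph{Step 2: blocks at separated levels.}
Fix $z$, and let $u=G\delta_z$ and $h=h_u$. By Proposition~\ref{pr:cliff}, outside an event of probability $CL^de^{-r^{1/3}}$, the function $h$ changes by at most $r^4$ along each edge of $\{x:3r<|x-z|_\infty\le2L\}$. Assume this, and assume $|u(z)|\ge e^{0.9n}$.

Put $x_t=z+(4r+t)e_1$ for $0\le t\le L$. Propagation to $z$ from the hyperplanes through $x_0$ and $x_1$ gives $h(x_0)\ge0.9n-r^2-Cr^5\ge0.8n$. Outside $\Lambda$ we have $|u|^2\le e^n$ by \eqref{eq:ward}, so $h(x_L)\le n/2$. Let $\varphi(t)$ be $h(x_t)$ truncated to the range $[0.6n,0.8n]$. Call $\varphi(t)-\varphi(t')$ the \emph{fall} of $[t,t']$.

Start from $[0,L]$, whose fall is $0.2n$. Divide the current interval, of fall $D$, into $b$ equal parts. If one of them has fall at least $D'=D/(2k+2)$, pass to it and repeat. During the first $M$ passages the fall remains at least $0.2n^{3/4}>r^4$, so the process stops before reaching length $1$. At that point $D'\ge\sqrt n$, and each of the $b$ parts has fall less than $D'$.

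Let $\varphi_0$ be the value at the left end of the final interval. For $1\le j\le k$ let $t_j$ be the first division point with $\varphi\le\varphi_0-(2j-1)D'$. Then $\varphi(t_j)>\varphi_0-2jD'$. Thus $t_1<\dots<t_k$, and the numbers $h_j=h(x_{t_j})$ satisfy
\begin{equation}\label{eq:levels}
h_1\le0.8n-\sqrt n,\qquad h_{j+1}\le h_j-\sqrt n,\qquad h_k\ge0.6n .
\end{equation}
The numbers $0,t_1,\dots,t_k$ are at least $\sqrt n/r^4>100\ell$ apart. So the blocks $B_j=x_{t_j}+Q_{30\ell}$ are disjoint, they lie in the region where $h$ is Lipschitz, and $|h-h_j|\le\ell^2$ on $B_j$. There are at most $L$ possible final intervals, and so at most $Lb^k$ possible sequences of blocks.

\smallskip\noindent\emph{Step 3: each block is resonant.}
Define $\kappa_j,T_j,G_j$ by setting $V=0$ and $\kappa=1$ on $B_{j+1}\cup\dots\cup B_k$, and changing nothing else. Since $Tu=\delta_z$, \eqref{eq:levels} gives
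\[
\|\kappa_j^{-1/2}T_ju\|\le e^{n/2}+CA(k\ell^d)^{1/2}e^{h_j-\sqrt n+\ell^2}\le e^{h_j-\sqrt n/2}.
\]
Every ball $O_r(x)$ with $x\in B_j$ contains a site where $|u|\ge e^{h_j-\ell^2}$. At such a site, \eqref{eq:test} bounds the modulus of the diagonal entry of $G_j$ below by $e^{\sqrt n-2\ell^2}\ge\beta^{-3}$. Hence all the events
\[
\mathcal E_j=\big\{|G_j(x,x)|\ge\beta^{-3}\text{ for at least a fraction $cr^{-d}$ of }x\in x_{t_j}+Q_\ell\big\}
\]
occur.

Now fix a sequence of disjoint blocks. By Proposition~\ref{pr:res} and Markov's inequality, the conditional probability of $\mathcal E_j$ given $V$ outside $B_j$ is at most $Cr^d\ell^{-1/14}\le\ell^{-1/20}\le b^{-2}$. The events $\mathcal E_1,\dots,\mathcal E_{j-1}$ do not depend on $V|_{B_j}$. Therefore $\PP(\mathcal E_1\cap\dots\cap\mathcal E_k)\le b^{-2k}$. Since $b^k=L^{d+2}$, \eqref{eq:red} yields
\[
\rho(I)\le C/L+L^d\big(Lb^{-k}+CL^de^{-r^{1/3}}\big)\le C/L .
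\]
\qed

\subsection{Proof of Theorem~\ref{th:law}}
Take a coupling with $\E|X-\tilde X|\le\delta$. Apply \eqref{eq:rank} in both directions with $\epsilon=\sqrt\delta$. By Markov's inequality,
\[
|N(E)-\tilde N(E)|\le\rho\big([E-\sqrt\delta,E+\sqrt\delta]\big)+\sqrt\delta .
\]
Theorem~\ref{th:energy} gives the result, after decreasing $c_d$. \qed

\subsection{Proof of Proposition~\ref{pr:lower}}
Here constants depend only on $d$. Let $a=-2d-1$. The operator with potential $a$ at one site and $0$ elsewhere has an eigenvalue $E_0\le-1$, with an exponentially decaying eigenfunction. Cutting it off at a suitable integer distance $R\asymp\log(1/\delta)$ gives a unit approximate eigenfunction with error at most $\delta/3$.

Let $\mu$ give mass $R^{-d}$ to $a$ and the remaining mass to $0$. Tile $\Z^d$ by cubes of side $4R$. With probability at least $c$, a tile contains exactly one site with $V=a$, and this site lies in its central cube of side $R$. Such a tile contains the support of an approximate eigenfunction $\psi$, as well as that of $(H-E_0)\psi$. Hence $\rho([E_0-\delta/3,E_0+\delta/3])\ge cR^{-d}$.

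Let $\tilde\mu$ be the translate of $\mu$ by $\delta$. Then $\dkr(\mu,\tilde\mu)=\delta$ and $\tilde N(E)=N(E-\delta)$. At $E=E_0+\delta/2$ we obtain $N(E)-\tilde N(E)\ge cR^{-d}$. \qed

\end{document}
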